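\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\def\ft{\mathfrak{t}}
\def\rrr{\mathbb{R}}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Small torus orbits in non-negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An isometric torus action on a closed manifold with non-negative sectional curvature and positive Ricci curvature has an orbit whose dimension is at most that of the orbit space. In particular, a torus acting almost freely has at most half the dimension of the manifold.
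\end{abstract}
\maketitle

\section*{Introduction}

The theory of torus actions in positive curvature rests on a fixed point theorem. By Berger \cite{Be} and Sugahara \cite{Su}, every such action has an orbit of dimension at most one. The slice representation at this orbit is the starting point for the maximal symmetry rank theorem of Grove and Searle \cite{GS} and for its extension by Wilking \cite{Wi}.

In non-negative curvature this first step is missing (cf. \cite{Se}), and the classification theorems in \cite{Wie, ES, DES} take the existence of a small orbit as a hypothesis. One is thus led to the following problem: {\it Which torus actions on non-negatively curved manifolds must have singular orbits, and how small must these be?} Our main result is an answer in all dimensions.

\begin{thmA}
Let $T^k$ act effectively and isometrically on a closed, connected riemannian $n$-manifold $M$ with $\sec\geq0$ and $\Ric>0$. Then
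\begin{enumerate}
\item[(i)] $T^k$ has an orbit of dimension at most $n-k$.
\end{enumerate}
In particular,
\begin{enumerate}
\item[(ii)] some isotropy group has dimension at least $2k-n$, and if the action is almost free, then $k\leq n/2$.
\end{enumerate}
The assumption $\Ric>0$ can be replaced by the weaker one that there is no non-zero action field $K$ with $\nabla K=0$ and $\Ric(K,K)=0$ at some point.
\end{thmA}

With the weaker assumption the estimate is attained across the whole range $n/2\leq k\leq 2n/3$ (cf. Example \ref{e:ex}). Since isotropy groups have dimension at most $n-k$, the theorem forces $k\leq2n/3$, and it supplies the hypothesis of \cite{ES, DES} when $3k\geq 2n-1$. It applies to all non-flat Einstein manifolds with $\sec\geq0$.

Positive Ricci curvature alone yields nothing of this kind. Torus bundles over connected sums of copies of $S^2\times S^2$ give free actions with $\Ric>0$ and $k=n-4$ (cf. \cite{SY, GPT}). Mouill\'e \cite{Mo2} finds an orbit of dimension at most $j$ when the intermediate curvature $\Ric_j$ is positive, but for $\Ric=\Ric_{n-1}$ this is vacuous.

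For simply connected $M$, Bott's conjecture on rational ellipticity predicts an orbit of dimension at most $n/3$, with no condition on the Ricci curvature (cf. \cite{GKR}). We do not prove this, nor do we remove the Ricci condition from Theorem A. The predicted bound does follow from our method in the following case. Call $T^k(p)$ a {\it shortest orbit} if every action field attains its minimal length at $p$.

\begin{thmB}
Let $T^k$ act effectively and isometrically on a closed, simply connected riemannian $n$-manifold with $\sec\geq0$. If $T^k(p)$ is a shortest orbit, then $2k+\dim T^k(p)\leq n$. In particular, if all action fields have constant length, then $k\leq n/3$.
\end{thmB}

The proofs combine Berger's extremal argument with the second variation of curvature at flat planes. As in Speran\c ca's work on foliations \cite{Sp}, we maximize the length of a covector. That the Gauss equation restricts commuting Killing fields is an observation of Wilking (cf. \cite{Mo1}). The case $y=0$ of our basic inequality is analogous to Tapp's condition at a soul \cite{Ta}. The use of vectors of maximal rank in Lemma \ref{l:end} is taken from submanifold theory (cf. \cite{Mr, Fl}).

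\section{Killing fields and flat planes}\label{s:1}

Throughout, $M$ is closed and connected with $\sec\geq0$, and $\ft$ is the Lie algebra of the torus $T=T^k$, viewed as a space of Killing fields. The tangent space to the orbit through $p$ is $\ft(p)$. For $K,L\in\ft$ put $A_K=\nabla K$. Let $H_{KL}$ be the self-adjoint operator representing $\frac12\Hess\la K,L\ra$, and write $H_K=H_{KK}$. The standard identities for commuting Killing fields are
\begin{equation}\label{id1}
\nabla_XA_K=R(X,K),\quad R(K,L)=[A_K,A_L],\quad A_KL=A_LK=-\tfrac12\grad\la K,L\ra .
\end{equation}
In particular, $A_KL$ is perpendicular to the orbits. Differentiating the last identity gives
\begin{equation}\label{id2}
H_{KL}v=R(K,v)L-A_KA_Lv .
\end{equation}
Thus the Jacobi operator of $K$ is $-A_K^2-H_K$, and
\begin{equation}\label{id3}
\la H_Kv,v\ra\leq|A_Kv|^2 .
\end{equation}

\begin{lemma}\label{l:phi}
Suppose $A_KK=A_KL=A_LL=0$ at $p$. Then the quadratic form
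\begin{align*}
\Phi_{KL}(y,v,w)={}&|H_{KL}y-A_Kv-A_Lw|^2-\la H_Ky-2A_Kw,\;H_Ly-2A_Lv\ra\\
&-\la H_Kv,v\ra-\la H_Lw,w\ra+2\la H_{KL}v,w\ra
\end{align*}
is non-negative for all $y,v,w\in T_pM$.
\end{lemma}

\begin{proof}
Translate $v$ and $w$ parallel to $\exp(\varepsilon y)$, and compute there the unnormalized curvature of the pair $K+\varepsilon w$, $L+\varepsilon v$. By \eqref{id1} we have $A_KL=-\varepsilon H_{KL}y+O(\varepsilon^2)$, and similarly for $A_KK$ and $A_LL$. Up to $O(\varepsilon^3)$,
\begin{align*}
\la R(K,L)L,K\ra&=|A_KL|^2-\la A_KK,A_LL\ra=\varepsilon^2\bigl(|H_{KL}y|^2-\la H_Ky,H_Ly\ra\bigr),\\
2\varepsilon\la R(K,L)L,w\ra&=2\varepsilon^2\bigl(\la H_Ly,A_Kw\ra-\la H_{KL}y,A_Lw\ra\bigr),
\end{align*}
and the term linear in $v$ is symmetric to the latter. The remaining terms are $\varepsilon^2$ times
$$\la R(v,K)K,v\ra+\la R(w,L)L,w\ra+2\la R(K,L)v+R(K,v)L,\,w\ra .$$
Evaluating these by \eqref{id1} and \eqref{id2}, we find that the total is $\varepsilon^2\Phi_{KL}(y,v,w)+O(\varepsilon^3)$.
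\end{proof}

We also need an infinitesimal form of the second Rauch comparison theorem.

\begin{lemma}\label{l:mono}
There is an $\varepsilon>0$ with the following property. Let $K$ be a Killing field and $\gamma$ a unit speed geodesic with $K'(0)=0$. Then $|K(t)|\leq|K(0)|$ for $0\le t\leq\varepsilon$, with equality only if $K$ is parallel along $\gamma|_{[0,t]}$.
\end{lemma}

\begin{proof}
Put $\theta(t)=\int_0^t\la R(K,\gamma')\gamma',K\ra$. Since the Jacobi operator is non-negative and bounded, $|K''|^2\leq c\,\theta'$ for a constant $c$. Hence $|K'|^2\leq ct\theta$, and
$$\la K,K'\ra=\int_0^t|K'|^2-\theta\leq(ct^2-1)\theta .$$
Both claims follow.
\end{proof}

\section{Covectors of maximal length}\label{s:2}

In this section $T$ is a non-trivial torus acting almost freely. The orbit through $p$ then defines an inner product on $\ft$, and hence one on $\ft^*$. Denote the latter by $\ell(p;\lambda,\mu)$, and write $\ell(p,\lambda)=\ell(p;\lambda,\lambda)$. If $K,L\in\ft$ are dual to $\lambda,\mu$ at $p$, then differentiating the inverse of the Gram matrix gives
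\begin{equation}\label{dual}
\begin{gathered}
d_p\ell(\,\cdot\,;\lambda,\mu)=2\la A_KL,\cdot\ra,\\
\Hess_p\ell(\,\cdot\,,\lambda)(X,X)=8|(A_KX)^\top|^2-2\la H_KX,X\ra ,
\end{gathered}
\end{equation}
where $\top$ denotes the component in $\ft(p)$. We call $(p,\lambda)$ a {\it maximal pair} if $\lambda\neq0$ and $\ell(\,\cdot\,,\lambda)$ attains its maximum at $p$. In this case $A_KK=0$ at $p$.

\begin{lemma}\label{l:strip}
Let $(p,\lambda)$ be a maximal pair, $K$ the dual of $\lambda$ at $p$, and $\gamma$ a geodesic from $p$ with $A_K\gamma'(0)=0$. Then for small $|t|$ the pair $(\gamma(t),\lambda)$ is maximal, and $K$ is dual to $\lambda$ at $\gamma(t)$.
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality and Lemma \ref{l:mono},
$$\ell(\gamma(t),\lambda)\geq\lambda(K)^2/|K(\gamma(t))|^2\geq\ell(p,\lambda).$$
By maximality, equality holds throughout.
\end{proof}

The purpose of this section is to find a point which is maximal, to second order, for many covectors at once.

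\begin{proposition}\label{p:gen}
There are $p\in M$ and $K_*\in\ft$ such that $E=\{L\in\ft\mid A_{K_*}L=0\text{ at }p\}$ has the following properties.
\begin{enumerate}
\item[(i)] $K_*\in E$, and $A_KL=0$ at $p$ for all $K,L\in E$.
\item[(ii)] $\la H_KX,X\ra\geq4|(A_KX)^\top|^2$ for all $X\in T_pM$ and all $K\in E$ near $K_*$.
\end{enumerate}
\end{proposition}

\begin{proof}
The maximum point need not depend smoothly on $\lambda$. We first show that, almost everywhere, it does so up to errors of infinite order.

\smallskip
Step 1. Choose a Borel map assigning to each $\lambda\neq0$ a maximal pair $(p,\lambda)$, and let $\nu$ be the image of Lebesgue measure under this map. Let $S\subset M\times\ft^*$ be a submanifold of least possible dimension with $\nu(S)>0$. We may assume that $S$ is relatively compact in a coordinate chart.

The zeros of finite order of a smooth function on $S$ lie in countably many hypersurfaces, each defined by a partial derivative. They therefore form a $\nu$-null set. Since a semialgebraic set is a finite union of submanifolds (cf. \cite{BCR}), we obtain:
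\begin{enumerate}
\item[$(*)$] If $j:S\to\rrr^m$ is smooth and $\Sigma\subset\rrr^m$ is semialgebraic, then at $\nu$-almost every point of $j^{-1}(\Sigma)$ the distance from $j$ to the stratum of $\Sigma$ containing its value vanishes to infinite order.
\end{enumerate}
By Sard's theorem, $S\to\ft^*$ is a submersion at $\nu$-almost every point $(p,\lambda)$. At such a point choose a smooth local section $\lambda'\mapsto(p(\lambda'),\lambda')$ with $p(\lambda)=p$, and put $\varphi(\lambda')=\ell(p(\lambda'),\lambda')$.

For each $r$ there is a constant $c_r$ such that, at every maximal pair in $S$, the Taylor polynomial $P$ of degree $r$ of $\ell(\,\cdot\,,\lambda)$ satisfies $P(\xi)\leq P(0)+c_r|\xi|^{r+1}$ on a fixed ball. This is a semialgebraic condition on $P$. Applying $(*)$ for all $r$, we see that at almost every $(p,\lambda)\in S$
\begin{equation}\label{flat}
\ell(z,\lambda')\leq\varphi(\lambda')+O\bigl((|\lambda'-\lambda|+\dist(z,p))^r\bigr)\quad\text{for all }r .
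\end{equation}
Likewise, the differential of $\ell(\,\cdot\,,\lambda')$ at $p(\lambda')$ vanishes to infinite order at $\lambda'=\lambda$.

\smallskip
Step 2. At such a pair let $K_*$ be dual to $\lambda$, and let $E^*\subset\ft^*$ correspond to $E$. We prove (i). Clearly $K_*\in E$. Let $L\in E$, with dual $\mu$. The plane spanned by $K_*$ and $L$ is flat by \eqref{id1}. Since $\sec\geq0$, it follows that
$$0=R(K_*,L)L=A_{K_*}A_LL .$$
So Lemma \ref{l:strip} applies to the geodesic $\gamma$ with $\gamma'(0)=A_LL$, and it gives
$$\ell(\gamma(t),\lambda+\varepsilon\mu)=\ell(p,\lambda)+2\varepsilon\mu(K_*)+\varepsilon^2\ell(\gamma(t),\mu).$$

On the other hand, $d_p\ell(\,\cdot\,;\lambda,\mu)=0$. Differentiating the critical point equation shows that the derivative of $p(\lambda')$ in the direction $\mu$ lies in the kernel of $\Hess_p\ell(\,\cdot\,,\lambda)$. Hence
$$\varphi(\lambda+\varepsilon\mu)=\ell(p,\lambda+\varepsilon\mu)+O(\varepsilon^3).$$
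Now \eqref{flat} with $\varepsilon=t^2$ and $r=6$ yields $\ell(\gamma(t),\mu)\leq\ell(p,\mu)+O(t^2)$. By \eqref{dual} this means $A_LL=0$, and (i) follows by polarization.

\smallskip
Step 3. Property (i) with a given value of $\dim E$ is a semialgebraic condition on $\lambda$ and the first derivatives of $\ell$. We have just seen that one of these conditions holds at almost every point of $S$. Apply $(*)$ once more, and retract onto the relevant stratum. For almost every $(p,\lambda)$ this gives a smooth family of subspaces $E^*(\lambda')$ with $E^*(\lambda)=E^*$ and the following property. For bounded $\mu\in E^*(\lambda')$, the differential of $\ell(\,\cdot\,,\lambda'+\mu)$ at $p(\lambda')$ is $O(|\lambda'-\lambda|^r)$ for all $r$. Fix such a pair.

Let $\Pi_{\lambda'}$ be a smooth family of projections onto $E^*(\lambda')$. For small $\mu\in E^*$ the implicit function theorem gives a curve $\lambda_t$, $0\leq t\leq1$, with
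$$\lambda_t+t\,\Pi_{\lambda_t}\mu=\lambda+\mu .$$
It runs from $\lambda+\mu$ to $\lambda$ with speed $O(|\mu|)$. By the property above, the derivative of $\ell(p(\lambda_t),\lambda+\mu)$ in $t$ is $O(|\mu|^r)$. Hence $\varphi(\lambda+\mu)=\ell(p,\lambda+\mu)+O(|\mu|^r)$, and \eqref{flat} becomes
$$\ell(z,\lambda+\mu)\leq\ell(p,\lambda+\mu)+O\bigl((|\mu|+\dist(z,p))^r\bigr)\quad\text{for all }r .$$

By (i), $p$ is a critical point of $\ell(\,\cdot\,,\lambda+\mu)$. Take $\dist(z,p)$ to be a high power of $|\mu|$. We find that the positive part of the largest eigenvalue of $\Hess_p\ell(\,\cdot\,,\lambda+\mu)$ vanishes to infinite order at $\mu=0$. As a semialgebraic function of $\mu\in E^*$, it therefore vanishes near $0$. By \eqref{dual}, this is (ii).
\end{proof}

\section{Stable systems}\label{s:3}

What remains is linear algebra. A {\it system} consists of a real vector space $E$, a euclidean space $V$, skew operators $A_K$ on $V$ depending linearly on $K\in E$, and self-adjoint operators $H_{KL}=H_{LK}$ depending bilinearly on $K,L\in E$. We require that $\Phi_{KL}\geq0$ for all $K,L\in E$. Taking $y=w=0$ gives \eqref{id3}. Consequently,
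\begin{equation}\label{ker}
A_Kz=0\ \text{ and }\ \la H_Kz,z\ra\geq0\quad\text{imply}\quad H_Kz=0 .
\end{equation}
A system is {\it non-degenerate} if $A_K=H_K=0$ only for $K=0$.

\begin{lemma}\label{l:const}
\begin{enumerate}
\item[(i)] If $K$ and $z$ are smooth curves with $A_Kz=H_Kz=0$, then $A_{\dot K}z=0$.
\item[(ii)] Suppose $H_K\geq0$ on an open subset of $E$, and let $A_{K}$ have maximal rank for some $K$ in this set. Then $Z=\ker A_K$ is annihilated by all $A_L$ and all $H_{LL'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $L=\dot K$. The function $t\mapsto\Phi_{KL}(0,tz,w)$ is affine and non-negative, hence constant. This gives $H_{KL}z=-2A_KA_Lz$. Differentiating the hypothesis, we get $A_Lz=-A_K\dot z$ and $2H_{KL}z=-H_K\dot z$. Together these say that $H_K\dot z=-4A_K^2\dot z$, so that
$$\la H_K\dot z,\dot z\ra=4|A_K\dot z|^2 .$$
By \eqref{id3}, $A_K\dot z=0$, which proves (i).

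In (ii) the kernel varies smoothly near $K$. By \eqref{ker} and (i) it is constant, and it is annihilated by $H_{K'}$ for all $K'$ near $K$. Now polarize.
\end{proof}

A subspace $C\subset V$ is {\it vertical} if $H_{KL}C=0$ and $A_KC\perp C$ for all $K,L\in E$. Given $C$, we put $\Lambda_K=(A_KC)^\perp$. We call $K$ {\it regular} if $A_K$ is invertible, and {\it stable} if $H_K\geq0$ on $\Lambda_K$. Finally, let
$$N=\{L\in E\mid A_LC=0\}.$$
Note that $\Lambda_K$ is constant on each coset of $N$.

\begin{lemma}\label{l:end}
Let $C$ be vertical in a non-degenerate system. Suppose that some component $D$ of the set of regular vectors in a coset of $N$ consists of stable vectors. Then $\dim E+\dim C\leq\dim V$. If $C=0$, then even $2\dim E\leq\dim V$.
\end{lemma}

\begin{proof}
Let $W\perp C$ be the span of all $A_KC$, and let $\Lambda$ be the value of $\Lambda_K$ on $D$. For $L\in N$, $K\in E$ and $a\in C$, the form $\Phi_{KL}(y,v,a)$ is affine in $a$, hence independent of $a$. This shows that
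\begin{equation}\label{kill}
A_LW=H_LW=0\qquad(L\in N).
\end{equation}

We first claim that $\dim E/N\leq\dim W$. Choose $a\in C$ so that $L\mapsto A_La$ has maximal rank, and suppose $A_La=0$. For $v\in C$ and $K\in E$ we have
$$0\leq\Phi_{KL}(0,v,ta)=|A_Kv|^2-4t\la A_Ka,A_Lv\ra\quad\text{for all }t.$$
So $A_Lv$ is perpendicular to the image of $K\mapsto A_Ka$. If $A_Lv\neq0$, then $a+\varepsilon v$ would give a larger rank. Thus $L\in N$, which proves the claim.

Put $b=\dim V-\dim C-\dim W$. It remains to show that $\dim N\leq b/2$. By \eqref{kill}, the operators $A_L$, $L\in N$, are supported on a fixed subspace of dimension $b$. Hence the Pfaffian $\Pf A_K$ has degree at most $b/2$ on our coset.

Consider a hypersurface of the coset, contained in $\partial D$, along which $A_K$ has constant rank. There $\ker A_K\subset\Lambda$, and $H_K\geq0$ on $\Lambda$ by continuity. By \eqref{ker} and Lemma \ref{l:const}(i), $\ker A_K$ is annihilated by $A_L$ for all $L$ tangent to the hypersurface. So the Pfaffian vanishes on the entire tangent hyperplane. It follows that, up to a set of codimension two, $D$ is a chamber of an arrangement of at most $b/2$ hyperplanes.

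If $\dim N>b/2$, then $D$ therefore contains a line $K+\rrr L$ with $0\neq L\in N$. Then $H_{K'}\geq0$ on $\Lambda$ for all $K'$ in the span of $K$ and $L$. The operator $B=A_K^{-1}A_L$ has no non-zero real eigenvalue, it annihilates $W$, and its image lies in $\Lambda$. For $K',L'$ in the span of $K$ and $L$, and for $v,w\in\Lambda$, the inequality $\Phi_{K'L'}(0,v,w)+\Phi_{K'L'}(0,w,-v)\geq0$ gives
\begin{equation}\label{real}
|A_{K'}v+A_{L'}w|^2+|A_{K'}w-A_{L'}v|^2\geq4\la A_{K'}w,A_{L'}v\ra-4\la A_{K'}v,A_{L'}w\ra .
\end{equation}

Suppose $B$ has a non-real eigenvalue. Take $K'=K$, and choose $L'$ so that $A_K^{-1}A_{L'}$ has the eigenvalue $i$. Then there are non-zero $v,w\in\Lambda$ with $A_{L'}v=A_Kw$ and $A_{L'}w=-A_Kv$. The left side of \eqref{real} vanishes and the right side is positive, a contradiction. So $B$ is nilpotent.

If $B\neq0$, choose $v$ with $w=Bv\neq0$ and $Bw=0$. Since $\Lambda+W=V$, we may take $v\in\Lambda$. Applying \eqref{real} to $K$, $tL$, $v$ and $tw$ gives $|A_Kv|^2\geq4t^2|A_Kw|^2$ for all $t$, which is absurd.

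Thus $A_L=0$. Now \eqref{ker} shows that $H_L\Lambda=0$, and with \eqref{kill} we get $H_L=0$. This contradicts non-degeneracy.
\end{proof}

In general, stability is lost before one reaches a singular vector. The key observation is that where this happens, one can trade dimensions of $E$ for the same number of vertical directions. For regular $K$ put
$$Y_K=\{y\in V\mid H_Ky\in A_KC\}.$$
The null space of the form $H_K$ restricted to $\Lambda_K$ is then $\Lambda_K\cap Y_K$.

\begin{lemma}\label{l:step}
Let $C$ be vertical. Let $\Sigma\subset E$ be a submanifold of codimension at most one, consisting of regular stable vectors, on which $\dim Y_K$ is constant. For $K\in\Sigma$ and $y\in Y_K$ there is a linear map $v:E\to V$ such that $E'=v^{-1}(C)$ has the following properties.
\begin{enumerate}
\item[(i)] $K\in E'$, and $y\in Y_{K'}$ for all regular $K'\in E'$.
\item[(ii)] If $\Sigma$ contains a neighborhood of $K$ in $E'$, then $C'=C+v(E)$ is vertical for the system restricted to $E'$.
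\end{enumerate}
\end{lemma}

\begin{proof}
Write $H_Ky=2A_Ka$ with $a\in C$, and define $v$ by
\begin{equation}\label{v}
A_Kv(L)=H_{KL}y-A_La .
\end{equation}
Then $v(K)=a$. The right side of \eqref{v} is perpendicular to $C$, so $v(L)\in\Lambda_K$. For any $u\in V$ we have
$$\Phi_{KL}(y,u,a)=|A_K(v(L)-u)|^2-\la H_Ku,u\ra .$$
By stability, $(y,v(L),a)$ is therefore a zero of the non-negative form $\Phi_{KL}$. The derivatives of $\Phi_{KL}$ in the second and third variables vanish there, that is,
\begin{equation}\label{null}
H_Kv(L)=0,\qquad A_K\bigl(H_Ly-2A_Lv(L)\bigr)=H_{KL}v(L).
\end{equation}
For $L\in E'$ the last expression vanishes. Hence $H_Ly=2A_Lv(L)$, which proves (i).

Next we show that
\begin{equation}\label{iso}
\la A_Kv(L),v(L_1)\ra=0\quad\text{for all }L,L_1\in E .
\end{equation}
Since $\dim Y_K$ is constant, $(y,a)$ extends to a smooth solution of $H_Ky=2A_Ka$ along $\Sigma$. Differentiating in a tangent direction $L$ gives
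$$2A_Kv(L)=2A_K\dot a-H_K\dot y .$$
The right side is perpendicular to $v(L_1)\in\Lambda_K\cap\ker H_K$. So the skew form in \eqref{iso} has a kernel of codimension at most one, and hence it is zero.

Now assume the hypothesis of (ii). For $K'\in E'$ near $K$, the construction applies to $K'$, $y$ and $a'=v(K')$, and gives a map $v'$. Fix $L_1\in E$, and let $\dot v$ be the derivative of $v'(L_1)$ at $K'=K$ in a direction $L\in E'$. By \eqref{v},
$$A_K\dot v=H_{LL_1}y-A_Lv(L_1)-A_{L_1}v(L).$$
Polarizing the second identity in \eqref{null}, and using $v(L)\in C$, we obtain $A_K^2\dot v=\frac12H_{KL}v(L_1)$. Differentiating $H_{K'}v'(L_1)=0$ gives $2H_{KL}v(L_1)=-H_K\dot v$. Thus $H_K\dot v=-4A_K^2\dot v$, and $\dot v=0$ by \eqref{id3}.

We have shown that $H_{LL_1}y=A_Lv(L_1)+A_{L_1}v(L)$ for all $L\in E'$. With $L=K'$ this says that $v'=v$. So for all $K'\in E'$ near $K$ we have $H_{K'}v(E)=0$, $v(E)\subset\Lambda_{K'}$, and \eqref{iso} with $K'$ in place of $K$. By linearity and polarization, $C'$ is vertical for $E'$.
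\end{proof}

\begin{proposition}\label{p:alg}
Let $C$ be vertical in a non-degenerate system. If the set of regular stable vectors has an interior point, then $\dim E+\dim C\leq\dim V$.
\end{proposition}

\begin{proof}
The proof is by induction on $\dim E$, the case $E=0$ being trivial. In Lemma \ref{l:step}(ii) we have $\dim E'+\dim C'=\dim E+\dim C$. Moreover, the vectors of $E'$ near $K$ are regular, and they are stable with respect to $C'\supset C$. So we are done by induction whenever this lemma applies with $E'\neq E$. Assume that it never does.

First let $\Sigma$ be an open set of regular stable vectors on which $\dim Y_K$ takes its minimal value. Then $E'=E$ for all $K\in\Sigma$ and $y\in Y_K$. By Lemma \ref{l:step}(i) there is a subspace $Y$ with $Y\subset Y_K$ for all regular $K$. Equality holds outside a proper algebraic subset $\Gamma$ of the regular set.

Choose a relatively closed semialgebraic set $\Gamma_2\subset\Gamma$, of codimension at least two in $E$, with the following property. The set $\Gamma-\Gamma_2$ is a smooth hypersurface, on which both $\dim Y_K$ and the property of being stable are locally constant.

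We claim that no $K\in\Gamma-\Gamma_2$ is stable. Otherwise, let $\Sigma$ be a small neighborhood of $K$ in $\Gamma$, and pick $y\in Y_K-Y$. By Lemma \ref{l:step}(i) all regular vectors of $E'$ lie in $\Gamma$. So $E'\neq E$ and part (ii) applies, contrary to our assumption.

Now choose a regular stable vector $K_0$ such that $\Gamma_2$ has codimension at least two in $K_0+N$. This holds for generic $K_0$. Let $D$ be the component of the regular set in $K_0+N$ that contains $K_0$. Then $D-\Gamma_2$ is connected, and its stable vectors form a non-empty closed subset. This subset is also open. Indeed, it misses $\Gamma$, and off $\Gamma$ the form $H_K$ on the fixed space $\Lambda_{K_0}$ has the fixed null space $\Lambda_{K_0}\cap Y$. By continuity all of $D$ is stable, and Lemma \ref{l:end} completes the proof.
\end{proof}

\section{Orbits of small dimension}\label{s:4}

We now combine the results of Sections \ref{s:2} and \ref{s:3}.

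\begin{proof}[Proof of Theorem A]
Let $T_0$ be the identity component of an isotropy group of maximal dimension $s$, and let $M_0$ be a component of its fixed point set. We must show that $k-s\leq n-k$, and we may assume $s<k$. The torus $T/T_0$ acts almost freely on the closed, totally geodesic submanifold $M_0$. Apply Proposition \ref{p:gen} to this action. Let $p\in M_0$ be the resulting point, and let $E\subset\ft$ be the preimage of the resulting subspace.

At $p$ we have $A_KL=0$ for all $K,L\in E$. By Lemma \ref{l:phi}, $E$ and $T_pM$ form a system. It is non-degenerate, because $A_K=H_K=0$ means that $\nabla K=0$ and $\Ric(K,K)=0$ at $p$.

All $A_K$ and $H_{KL}$ commute with $T_0$, so they preserve $T_pM_0$ and its orthogonal complement. Let $I$ be a generic element in the Lie algebra of $T_0$. Adding $tI$ to $K$ changes nothing on $T_pM_0$. On the complement, $H_{K+tI}=-t^2A_I^2+O(t)$ is positive definite for large $t$. Hence
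\begin{equation}\label{four}
\la H_KX,X\ra\geq4|(A_KX)^\top|^2\quad\text{for all }X\in T_pM
\end{equation}
holds for all $K$ in a non-empty open subset of $E$.

Choose $K$ in this set with $A_K$ of maximal rank, and put $Z=\ker A_K$ and $V=Z^\perp$. By Lemma \ref{l:const}(ii), the system restricts to a non-degenerate system on $V$, in which $K$ is regular. If $A_KX\in\ft(p)$, then \eqref{four} and \eqref{id3} give $A_KX=0$. So $V$, being the image of $A_K$, meets $\ft(p)$ trivially, and
$$\dim V\leq n-(k-s).$$

Let $C$ be the orthogonal projection of $\ft(p)$ to $V$. For $K',L\in E$ and $L'\in\ft$, the identities \eqref{id1} and \eqref{id2} give $H_{K'L}L'=-A_{L'}A_{K'}L=0$ and $A_{K'}L'\perp\ft(p)$. Hence $C$ is vertical. By the definition of $E$, we have $L'(p)\in Z$ if and only if $L'\in E$. Thus $\dim C=k-\dim E$. All vectors near $K$ are regular and stable, so Proposition \ref{p:alg} yields
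$$k=\dim E+\dim C\leq\dim V\leq n-(k-s).$$
This proves (i), and (ii) is a reformulation.
\end{proof}

\begin{proof}[Proof of Theorem B]
At $p$ we have $A_KK=0$ and $H_K\geq0$ for all $K\in\ft$. By polarization and Lemma \ref{l:phi}, $\ft$ and $T_pM$ form a system.

To see that it is non-degenerate, suppose $A_K=0$ at $p$. Since $|K|$ is minimal at $p$, repeated use of Lemma \ref{l:mono} shows that $K$ is parallel along every geodesic from $p$. The pull-back of $dK^\flat$ by $\exp_p$ is then a closed $2$-form annihilated by the radial field. It is therefore invariant under dilations, and hence zero. So $K$ is parallel on $M$. As $M$ is closed and simply connected, $K=0$.

By Lemma \ref{l:const}(ii) we may restrict the system to the image $V$ of a generic $A_K$, and $V\perp\ft(p)$. Every vector is stable for $C=0$, so Lemma \ref{l:end} gives
$$2k\leq\dim V\leq n-\dim T(p).$$
If all action fields have constant length, then every orbit is shortest and has dimension $k$.
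\end{proof}

We conclude with the actions that attain our bounds.

\begin{example}\label{e:ex}
The standard $T^2$-action on $S^3\subset\mathbb{C}^2$ has circles as its smallest orbits. The action $(a,b)\cdot(z_1,z_2,w)=(az_1,bz_2,abw)$ of $T^2$ on $S^3\times S^1$ is free. In both cases $\nabla K$ vanishes nowhere for any action field $K\neq0$. Hence Theorem A, with the weaker assumption, applies to the product action on
$$(S^3)^i\times(S^3\times S^1)^j .$$
Here $k=2i+2j$ and $n=3i+4j$, and the smallest orbits have dimension $i+2j=n-k$. The ratio $k/n$ takes every rational value in $[1/2,2/3]$, and for $j=0$ the Ricci curvature is positive. Flat tori show that some assumption beyond $\sec\geq0$ is necessary. Equality in Theorem B holds for the product of the Hopf actions on $(S^3)^k$.
\end{example}

\end{document}
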